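\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\up}{\mathbf{e}}
\newcommand{\e}{\epsilon}
\newcommand{\om}{\omega}
\newcommand{\pa}{\partial}
\newcommand{\nc}{\nleftrightarrow}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\step}[2]{\medskip\noindent\emph{\textbf{Step #1: (#2)}}}

\begin{document}
\title{The Wulff crystal of supercritical bond percolation\\ has no edges or corners}
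\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the surface tension of supercritical bond percolation on $\Z^d$ for $d\ge3$. This is the norm whose isoperimetric problem determines the shape of a large finite cluster. We show that it is strictly convex for every $p\in(p_c,1)$. Equivalently, the Wulff crystal has a $C^1$ boundary, with no corners and no edges of any dimension. The proof is non-perturbative. It combines a correlation inequality of van den Berg, H\"aggstr\"om and Kahn with entropy estimates for two interfaces that are made to cross.
\end{abstract}
\maketitle

\section{Introduction and results}

A norm $\tau$ on $\R^d$ assigns an energy to a region, namely the integral of $\tau$ over the normals of its boundary. At fixed volume, this energy is least for a dilate of the \emph{Wulff shape}
\[
\{x\in\R^d : x\cdot\nu\le\tau(\nu)\text{ for all }\nu\in\R^d\}.
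\]
Lattice models produce such norms through subadditive limits. The construction gives convexity and the lattice symmetries, but it does not even tell us whether the Wulff shape is a polytope.

We work with bond percolation on $\Z^d$. Under $\prob_p$, each nearest-neighbor edge is \emph{open} with probability $p$ and \emph{closed} otherwise, independently. The components of the open subgraph are \emph{clusters}. For $p>p_c(d)$ there is a unique infinite cluster, whose density we call $\theta_p$. We write $P\nc Q$ when no open path joins the vertex sets $P$ and $Q$, and $\pa S$ for the set of edges with exactly one endpoint in $S$.

\subsection{A question}
Take a right cylinder of height $H$ whose base is a fixed convex set, normal to the unit vector $\nu$ and dilated by $L$. Let $\mathrm{cut}$ be the least number of open edges whose removal disconnects the two bases inside the cylinder. Letting $H\to\infty$ with $H/L\to0$ produces two norms for $p\in(p_c,1)$:
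\begin{equation}\label{eq:tau}
\beta_p(\nu):=\lim\frac{\mathrm{cut}}{\text{area of the base}},\qquad
\tau_p(\nu):=-\lim\frac{\log\prob_p(\mathrm{cut}=0)}{\text{area of the base}}.
\end{equation}
The first governs the isoperimetry of the infinite cluster and of the giant component \cite{BLPR,G2,G3}. The second is the \emph{surface tension}. Its Wulff shape $W_p$, the \emph{Wulff crystal}, is the limit shape of a large finite cluster, by work of Alexander, Chayes and Chayes \cite{ACC} in the plane and of Cerf \cite{C00,C06} in higher dimensions.

Gold \cite{G2} points to the regularity and strict convexity of the norm as an obstacle to understanding the limiting variational problems. For $\tau_p$ in dimension two, both follow from duality and the Ornstein--Zernike theory of Campanino and Ioffe \cite{CI}. For $d\ge3$ we know of no published proof of strict convexity at any value of $p$.

\subsection{Results}

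\begin{thm}\label{thm:main}
Let $d\ge3$ and $p\in(p_c(d),1)$. If $\nu,\nu'\in\R^d$ are linearly independent, then
\[
\tau_p(\nu+\nu')<\tau_p(\nu)+\tau_p(\nu').
\]
\end{thm}

\begin{coro}\label{cor:main}
Let $d\ge3$ and $p\in(p_c(d),1)$. The boundary of $W_p$ is a $C^1$ hypersurface.
\end{coro}

\begin{rmk}
Theorem \ref{thm:main} is much stronger than a strict form of the simplex inequality discussed in \cite{Pf}. That inequality involves $d$ independent normals, so it excludes vertices of $W_p$ but allows sharp edges. Note also that the rescaled crystal tends to a cube as $p\to1$; see \cite{CK}. Corollary \ref{cor:main} says that every edge of this cube is rounded off as soon as $p<1$.
\end{rmk}

\subsection{Outline}
We suppose that $\tau_p$ has a flat piece. In Section \ref{sec:energy} we build a submodular free energy, which measures the cost of steering an interface along a prescribed surface.

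In Section \ref{sec:cheap} we use the flat piece to fold an interface into corrugations of period $a$, at a cost of only $o(1/a)$ per unit area. The two slopes of the corrugation are extreme points of the flat piece. In Section \ref{sec:flat} we deduce that the interface keeps these slopes down to a scale independent of $a$.

In Section \ref{sec:cross} we let two corrugated interfaces cross. An entropy inequality shows that the crossing points are nearly deterministic. We then explore both configurations towards these points with shared randomness, and gain a constant factor at each of them. The total gain is of order $1/a$ per unit area, which is a contradiction.

\subsection{Discussion and context}
The closest earlier results concern random height functions. Sheffield \cite{Sh} proved strict convexity for convex nearest-neighbor potentials by cluster swapping, and Lammers and Tassy \cite{LT} treated monotone Lipschitz potentials. The plan of crossing two surfaces of different slopes and then improving them locally comes from these works. Their proofs do not apply here. A percolation interface is not a graph, and its law has no known swapping symmetry. We rely instead on the inequality of van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. Strict convexity was also recently announced for planar first-passage percolation with exponential weights \cite{OAI}.

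Several other tools are adapted from earlier work. Lemma \ref{lem:cut} is in the spirit of Zhang \cite{Zh}, Lemma \ref{lem:sort} uses the uncrossing of submodular functions \cite{Lo}, and Lemma \ref{lem:ld} is a version of Cerf's interface estimate \cite{C06}. Conditioning on a sparse random set of variables is the pinning idea of Montanari \cite{Mo}. The entropy accounting in Section \ref{sec:bridge} is related to the transport proof of the four functions theorem in \cite{GRST}.

\subsection{Open problems}
\emph{\textbf{(1)}} We do not prove strict convexity of $\beta_p$. Our argument translates one interface relative to the other, which cannot be done in a fixed environment.

\emph{\textbf{(2)}} Is the curvature of $W_p$ bounded above? Our proof gives no modulus of convexity.

\section{The marked free energy}\label{sec:energy}

\subsection{Coordinates and conventions}
Fix $d$ and $p$, and write $\tau=\tau_p$ and $\prob=\prob_p$. Until the end of Section \ref{sec:cross}, we suppose that $\tau(\nu+\nu')=\tau(\nu)+\tau(\nu')$ for some independent $\nu,\nu'$. Choose $w\in W_p$ with $w\cdot(\nu+\nu')=\tau(\nu+\nu')$. Then
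\[
\cK:=\{x\in\R^d:\tau(x)=w\cdot x\}
\]
is a closed convex cone containing $\nu$ and $\nu'$. Choose a primitive vector $\up\in\Z^d$ so close in direction to $w$ that $\up\cdot x\ge c|x|$ on $\cK$.

Completing $\up$ to a basis of $\Z^d$ gives volume-preserving coordinates $x=(y,z)\in\R^{d-1}\times\R$ in which $\up=(0,1)$. We call this direction \emph{vertical}. Edges, cubes, distances and the sup-norm balls $B(x,r)$ keep their usual meaning. For a \emph{slope} $\sigma\in\R^{d-1}$, define $\nu_\sigma$ by $\nu_\sigma\cdot x=z-\sigma\cdot y$, and set
\begin{gather*}
f(\sigma):=\tau(\nu_\sigma),\qquad U_\sigma:=\{x\in\Z^d:\nu_\sigma\cdot x\le0\},\\
\Lambda^\sigma_{L,H}:=\{x\in\Z^d: y\in[c_0,L-c_0]^{d-1},\ |\nu_\sigma\cdot x|\le H\}.
\end{gather*}
Here $c_0$ is the largest change of a coordinate of $y$ along an edge. Closing all edges near the lateral boundary of this slab costs $e^{O(HL^{d-2})}$. By \eqref{eq:tau}, the cost of disconnecting its top from its bottom is therefore $f(\sigma)L^{d-1}$ to leading order. For fixed $H$, the cost is at least this large.

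The set $\{\sigma:\nu_\sigma\in\cK\}$ is compact and convex, and it is not a point. Fix two of its extreme points $u^\circ,v^\circ$, with $u_1^\circ>v_1^\circ$ after relabelling. Given a large integer $a$, choose rational slopes $u,v$ within $a^{-d}$ of $u^\circ,v^\circ$, and put
\[
\xi:=\tfrac12(u+v),\qquad \zeta:=\tfrac12(u-v),\qquad K:=\lceil a^{9/10}\rceil,\qquad \rho:=K^{-d}.
\]
Then
\begin{equation}\label{eq:flatpiece}
f(u)+f(v)\le2f(\xi)+Ca^{-d},\qquad w\cdot\nu_\xi\ge f(\xi)-Ca^{-d}.
\end{equation}

Fix $p'\in(p_c,p)$ and an integer $\ell$. A vertex $x$ is \emph{good} if $B(x,\ell)$ contains an open path of diameter at least $\ell$, and all such paths in $B(x,5\ell)$ are connected inside $B(x,10\ell)$. Otherwise it is \emph{bad}. Good vertices within distance $4\ell$ of each other have their long paths in one cluster. A \emph{block} is a cube $x+[0,\ell)^d$ with $x\in\ell\Z^d$, and it is good or bad according to $x$. Blocks are adjacent if their closures meet. By Proposition \ref{prop:inputs} we may fix $\ell$ so large, for both $p$ and $p'$, that all Peierls sums below converge. Their combinatorial constants do not depend on $\ell$.

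Constants $c,C$ depend only on $d,p,p',\ell,w,u^\circ,v^\circ$ and the basis. The other parameters are chosen in the order $\eta$, $R$, $R'$, $\Delta$, $\e_0$, $a$, $H$, $L$. We let $L$ run through the factorials, and $o(1)$ tends to zero when $L\to\infty$ and then $a\to\infty$.

\subsection{A correlation inequality}
Consider independent percolation on a finite graph, with vertex sets $P$ and $Q$. Let $C_P$ and $C_Q$ be the sets of edges on open paths from $P$ and from $Q$. An event determined by $(C_P,C_Q)$ is \emph{$P$-like} if it is increasing in $C_P$ and decreasing in $C_Q$, and \emph{$Q$-like} in the opposite case. For instance, $\{A\nc Q\}$ and $\{A\leftrightarrow P\}$ are $P$-like.

\begin{lem}\label{lem:bhk}
Let $\cD=\{P\nc Q\}$. If $F_1,F_2$ are $P$-like and $G_1,G_2$ are $Q$-like, then
\[
\prob(\cD\cap F_1\cap G_1)\,\prob(\cD\cap F_2\cap G_2)\le\prob(\cD\cap F_1\cap F_2)\,\prob(\cD\cap G_1\cap G_2).
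\]
\end{lem}
\begin{proof}
Condition on $\cD$. By Theorem \ref{thm:bhk}, the pairs on the left are negatively correlated and the pairs on the right are positively correlated.
\end{proof}

Write $Z(P,Q):=\prob(P\nc Q)$.

\begin{lem}\label{lem:strict}
For all vertex sets $A_1,A_2,B_1,B_2$,
\begin{equation}\label{eq:four}
Z(P\cup A_1,Q\cup B_1)\,Z(P\cup B_2,Q\cup A_2)\le Z(P\cup A_1\cup B_2,Q)\,Z(P,Q\cup A_2\cup B_1).
\end{equation}
Suppose also that the graph is a subgraph of $\Z^d$ with parameter $p$, and that it contains $M$ paths from $A_1\cap A_2$ to $B_1\cap B_2$. If these have length at most $k$, avoid $P\cup Q$ and are at mutual distance at least three, then the right side may be multiplied by $(1-c^k)^M$.
\end{lem}
\begin{proof}
For \eqref{eq:four}, apply Lemma \ref{lem:bhk} with $F_1=\{A_1\nc Q\}$, $G_1=\{B_1\nc P\}$, $F_2=\{B_2\nc Q\}$ and $G_2=\{A_2\nc P\}$. This discards the requirement $A_1\nc B_1$, which we now use.

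Shorten the paths so that only their ends lie in $(A_1\cap A_2)\cup(B_1\cap B_2)$. Split each vertex of this set into leaves, one for each incident edge. This changes none of the four probabilities. Call a path a \emph{bridge} if it is open and every other edge at its interior vertices is closed. Turning a path into a bridge preserves $\cD\cap F_1\cap G_1$. Given this event and all remaining edges, each path is therefore a bridge with probability at least $c^k$. A bridge joins $A_1$ to $B_1$, so the first factor in \eqref{eq:four} is at most $(1-c^k)^M\,\prob(\cD\cap F_1\cap G_1)$.
\end{proof}

\subsection{Closed cuts}
For finite $\Lambda\subset\Z^d$, let $E(\Lambda)$ be the set of edges with an endpoint in $\Lambda$. For $U\subset\Z^d$, let $\cD_\Lambda(U)$ be the event that no open path in $E(\Lambda)$ joins $U\setminus\Lambda$ to $U^c\setminus\Lambda$.

In the next lemma $\Lambda$ is one of our slabs, and $U$ is the region below a Lipschitz graph running through it. We treat the edges of $\pa U\setminus E(\Lambda)$ as closed. The $O(L^{d-2})$ such edges near $\Lambda$ form the \emph{rim}.

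\begin{lem}\label{lem:cut}
Suppose $\cD_\Lambda(U)$ occurs, and that some clusters in $\Lambda$ of diameter at least $\ell$ have been assigned a side, ``in'' or ``out''. Then there is $S\subset\Z^d$ which equals $U$ off $\Lambda$, respects the assignment, and has the following properties.
\begin{enumerate}
\item Each edge of $\pa S\cap E(\Lambda)$ is closed, and lies within $C_d\ell$ of a bad block or of the rim.
\item Each component of $\pa S\cap E(\Lambda)$ touches the rim or encloses an assigned cluster. Here two edges are adjacent if they lie on a common unit square.
\end{enumerate}
\end{lem}
\begin{proof}
A cluster meeting $\Lambda^c$ receives the side dictated by $U$. The remaining unassigned clusters of diameter at least $\ell$ are out. Every other cluster copies the side of a nearest cluster of diameter at least $\ell$. Let $S_0$ be the union of the clusters that are in, so that $\pa S_0$ is closed.

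Consider an edge far from the bad blocks and the rim. Near it there is exactly one cluster of diameter at least $\ell$, and the small clusters in $\Lambda$ copy its side. If a nearby small cluster meets $\Lambda^c$, then by convexity a short path in $\Lambda^c$ leads from it to a good block well outside $\Lambda$. So it too has the side of the long cluster. The edge is thus not in $\pa S_0$, which proves (1) for $S_0$.

A component of $\pa S_0$ contained in $E(\Lambda)$ meets each unit square in an even number of edges, so it bounds a subset of $\Lambda$. Whenever this subset contains no assigned cluster, reverse the sides on it. This deletes the component and yields (2).
\end{proof}

\subsection{Marks and sorting}
\emph{Mark} each vertex of $\Lambda$ independently with probability $\rho$, and mark every vertex outside $\Lambda$. Let $\cD^\rho_\Lambda(U)$ be the event that no open path in $E(\Lambda)$ joins a marked vertex of $U$ to a marked vertex of $U^c$. Define
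\[
F_\Lambda(U):=-\log\prob\big(\cD^\rho_\Lambda(U)\big)\ge0.
\]
We can represent each mark by a pendant edge of parameter $\rho$. Then \eqref{eq:four} gives
\begin{equation}\label{eq:submod}
F_\Lambda(U\cup U')+F_\Lambda(U\cap U')\le F_\Lambda(U)+F_\Lambda(U').
\end{equation}
If $\Lambda_1,\dots,\Lambda_k\subset\Lambda$ are disjoint and non-adjacent, then
\begin{equation}\label{eq:glue}
F_\Lambda(U)\le\sum_iF_{\Lambda_i}(U)+C\,\Big|\pa U\cap E(\Lambda)\setminus\bigcup_iE(\Lambda_i)\Big|.
\end{equation}
To see this, close the edges counted in the last term, and cut an offending path at its visits to $(\bigcup_i\Lambda_i)^c$.

Suppose that in each vertical column $U$ contains all low points and no high points. By \eqref{eq:glue}, $F_\Lambda(U)$ eventually decreases as $\Lambda$ exhausts the infinite cylinder over $[c_0,L-c_0]^{d-1}$. The limit $F_L(U)$ satisfies \eqref{eq:submod} and is invariant under vertical translations.

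Call $U$ \emph{periodic of slope $\sigma$} if it is invariant under a full-rank lattice in $\nu_\sigma^\perp$ and equals $U_\sigma$ outside a bounded neighborhood of that hyperplane.

\begin{lem}\label{lem:Phi}
If $U$ is periodic of slope $\sigma$, then
\[
\Phi(U):=\lim_{L\to\infty}\frac{F_L(U)}{L^{d-1}}=\lim_{H\to\infty}\limsup_{L\to\infty}\frac{F_{\Lambda^\sigma_{L,H}}(U)}{L^{d-1}}
\]
exists, is unchanged when $U$ is translated, and is at least $f(\sigma)$.
\end{lem}
\begin{proof}
Let $U'$ be a translate of $U$. Pack $\Lambda^\sigma_{L,H}$ with translates of $\Lambda^\sigma_{L_1,H_1}$ in which $U'$ looks like $U$. For $H\gg H_1\gg1$, \eqref{eq:glue} gives
\[
\limsup_L\frac{F_L(U')}{L^{d-1}}\le\limsup_L\frac{F_{\Lambda^\sigma_{L,H}}(U')}{L^{d-1}}\le\frac{F_{\Lambda^\sigma_{L_1,H_1}}(U)}{L_1^{d-1}}+\frac{C(U)}{L_1}.
\]
Let $H$ and then $H_1$ tend to infinity, and take the lower limit in $L_1$. The final claim holds because $\cD^\rho_\Lambda(U)$ disconnects the top of the slab from its bottom.
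\end{proof}

\begin{lem}\label{lem:sort}
Let $U_1,\dots,U_k,V_1,\dots,V_k$ be periodic, of possibly different slopes, and let $s\ge1$ be an integer. Suppose that the sets $V_i+js\up$, $j\in\Z$, are totally ordered by inclusion, and that
\[
\sum_{i=1}^k\sum_{j\in\Z}(\mathbf 1_{U_i}-\mathbf 1_{V_i})(x+js\up)=0\quad\text{for all }x.
\]
Then $\sum_i\Phi(V_i)\le\sum_i\Phi(U_i)$.
\end{lem}
\begin{proof}
Fix $L$, and restrict all sets to $y\in[0,L]^{d-1}$. Let $g_m$ be the sum of the indicators of $U_i+js\up$ over all $i$ and $|j|\le m$. Define $g_m'$ likewise from the $V_i$. Repeatedly replacing two sets by their union and intersection turns the first family into the superlevel sets of $g_m$. By \eqref{eq:submod}, this does not increase the sum of $F_L$.

We have $g_m=g'_m$ for $|z|\le ms-O_L(1)$. Above this range both functions are $O_L(1)$, and below it both are within $O_L(1)$ of their maximum. So all but $O_L(1)$ of their superlevel sets coincide. Those of $g'_m$ are the sets $V_i+js\up$. Since $F_L\ge0$, dividing by $2m$ and letting $m\to\infty$ gives $\sum_iF_L(V_i)\le\sum_iF_L(U_i)$.
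\end{proof}

\section{Continuous to discrete: corrugations are cheap}\label{sec:cheap}

\subsection{Steering along a plane}

\begin{prop}\label{prop:plane}
For $\sigma\in\{u,v\}$ we have $\Phi(U_\sigma)\le f(\sigma)+CK^{1-d}\log K$.
\end{prop}
\begin{proof}
\step{I}{A cut of bounded area} Let $\Lambda=\Lambda^\sigma_{L,\sqrt L}$, with $L$ so large that
\[
\prob(\cD_\Lambda(U_\sigma))\ge\exp\big(-(f(\sigma)+K^{1-d})L^{d-1}\big).
\]
On this event take $S$ from Lemma \ref{lem:cut}, with no assigned clusters. By a Peierls bound, $\pa S\cap E(\Lambda)$ meets $m\ge L^{d-1}$ or more blocks with probability at most $e^{-m}$. So $|\pa S\cap E(\Lambda)|\le CL^{d-1}$ on at least half of the event.

\step{II}{Rounding the cut} Partition $\Z^d$ into cubes of side $K$. Inside $\Lambda$, let $U$ be the union of the cubes in which $S$ has a majority. Outside $\Lambda$, let $U=U_\sigma$. The isoperimetric inequality in each cube gives $|S\triangle U|\le CKL^{d-1}$.

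The set $U$ is determined by the adjacent pairs of cubes near $\Lambda$ with different majorities. Each such pair contains $cK^{d-1}$ edges of $\pa S$, so there are at most $k=C(L/K)^{d-1}$ pairs. They all meet one connected set of size $CL^{d-1}$, namely $\pa S\cup\pa U_\sigma$ near $\Lambda$. Listing them along a tour of this set encodes them by a starting point and at most $k$ integer vectors of total length $CL^{d-1}$. Hence $U$ takes at most $\exp(Ck\log K)$ values.

Fix the most likely value. If no vertex of $S\triangle U$ is marked, then $\cD^\rho_\Lambda(U)$ occurs. As $\rho K=K^{1-d}$, we obtain
\[
F_\Lambda(U)\le\big(f(\sigma)+CK^{1-d}\log K\big)L^{d-1}.
\]

\step{III}{Flattening} Repeat $U$ with period $L$ along $\nu_\sigma^\perp$. By \eqref{eq:glue}, the resulting periodic set obeys the bound claimed for $\Phi$. Let $U_1,\dots,U_m$ be its translates by the vectors $(y,0)$, $y\in\{0,\dots,L-1\}^{d-1}$.

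Define the height of a set over $y$ as its signed number of points in that column relative to $\{z\le0\}$. The heights of the $U_i$ add up to $m\sigma\cdot y+q$ for some integer $q$. So do the heights of the half-spaces
\[
V_j=\{z\le\sigma\cdot y+(q+j)/m\},\qquad 0\le j<m.
\]
Each $V_j$ is a lattice translate of $U_\sigma$, because $\sigma$ is rational. Lemma \ref{lem:sort} with $s=1$ completes the proof.
\end{proof}

\subsection{Steering along a corrugation}
Define
\[
V_\pm:=\{x\in\Z^d: z\le\xi\cdot y\pm\dist(\zeta\cdot y,a\Z)\}.
\]
Then $V_-\subset V_+\subset V_-+a\up$. In each column, $U_u$ and $U_v$ are obtained from $V_+$ and $V_-$, in some order, by opposite shifts in $a\Z\up$. So Lemma \ref{lem:sort} gives $\Phi(V_+)+\Phi(V_-)\le\Phi(U_u)+\Phi(U_v)$.

Both terms on the left are at least $f(\xi)$. By \eqref{eq:flatpiece}, Proposition \ref{prop:plane} and Lemma \ref{lem:Phi}, we may fix $H\ge a^2$ so that $\Lambda:=\Lambda^\xi_{L,H}$ satisfies
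\begin{equation}\label{eq:corr}
F_\Lambda(V_\pm)\le\big(f(\xi)+CK^{1-d}\log K\big)L^{d-1}\quad\text{for all large }L.
\end{equation}

Let $V$ be either of $V_\pm$. Put $\Sigma:=\Lambda^\xi_{L,3a}$ and $r:=\lceil a^{19/20}\rceil$. A cluster is \emph{large} if it has at least $\theta_pr^d/2$ vertices in $\Sigma$. Assign a large cluster contained in $\Lambda$ the side ``in'' if most of these vertices lie in $V$, and ``out'' otherwise. On $\cD_\Lambda(V)$, let $S=S(\om)$ be the set given by Lemma \ref{lem:cut}.

We also record the obstacles to connectivity around $\pa S$. Let $R$ be a large integer, and let $\Gamma_0$ be the set of blocks meeting $\pa S\cap E(\Lambda)$. A component $\mathcal C$ of bad blocks is \emph{attached} if it meets $\Lambda^\xi_{L,4H}$ and
\begin{equation}\label{eq:attach}
|\mathcal C|\ge\log^2\big(R+\dist(\mathcal C,\Gamma_0)\big).
\end{equation}
Let $\Gamma$ be the union of $\Gamma_0$ and the attached components.

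\begin{lem}\label{lem:count}
Let $m\ge L^{d-1}$.
\begin{enumerate}
\item We have $\prob(\cD_\Lambda(V),\,|\Gamma|\ge m)\le e^{-m}$.
\item Fix a partition into cubes of side $R$. If $|\Gamma|\le m$, the family of cubes meeting $\Gamma$ has at most $Cm/\log R$ members and takes at most $e^{Cm/\log R}$ values.
\end{enumerate}
\end{lem}
\begin{proof}
At most $O(L^{d-2})$ components of $\Gamma_0$ touch the rim. Any other component encloses a large cluster, so it has at least $a$ blocks and comes within bounded distance of $\Sigma$. Roots for these components can be chosen in $\exp(C(m/a)\log a)$ ways.

There are at most $m/\log^2R$ attached components. By \eqref{eq:attach}, one of size $s$ has a root within distance $e^{\sqrt s}$ of $\Gamma_0$. We describe this root by a cube meeting $\Gamma_0$ and a displacement. The displacements take at most $\exp(C\sum\sqrt s)\le\exp(Cm/\log R)$ values. The multiset of cubes takes at most $2^{k+k'}$ values, where $k$ cubes meet $\Gamma_0$ and $k'$ components are attached. Finally, a component of size $s$ meets a connected family of at most $C(1+s/R)$ cubes. This proves (2).

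The same description with blocks in place of cubes leaves at most $C_d^m$ possibilities for $\Gamma$ of size $m$. Away from the rim, each block of $\Gamma$ is within $C_d\ell$ of a bad block. Our choice of $\ell$ now gives (1).
\end{proof}

\begin{prop}\label{prop:event}
There is an event $E^0\subset\cD_\Lambda(V)$ with
\[
\prob(E^0)\ge2\exp\big(-(f(\xi)+a^{-3/2})L^{d-1}\big)
\]
on which $|\Gamma|\le CL^{d-1}$ and $|(S\triangle V)\cap\Sigma|=o(aL^{d-1})$.
\end{prop}
\begin{proof}
Let $Y$ count the vertices of $(S\triangle V)\cap\Sigma$ whose cluster is large or meets $\Lambda^c$. On $\cD^\rho_\Lambda(V)$, no cluster carries marks from both $V$ and $V^c$. There are at most $C|\Sigma|/r^d$ large clusters, so
\[
\prob\big(\cD^\rho_\Lambda(V)\mid\om\big)\le2^{C|\Sigma|/r^d}e^{-\rho Y}\mathbf 1_{\cD_\Lambda(V)}.
\]
Let $\delta=a^{-1/40}$. Both $|\Sigma|/r^d$ and $L^{d-1}K^{1-d}\log K$ are $o(\delta\rho|\Sigma|)$, and $\cD_\Lambda(V)$ costs at least $f(\xi)L^{d-1}$ to leading order in $L$. By \eqref{eq:corr}, the event $\{Y>\delta|\Sigma|\}$ thus carries a negligible part of $\cD^\rho_\Lambda(V)$. By Lemma \ref{lem:count}, so does $\{|\Gamma|>CL^{d-1}\}$.

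Partition $\Z^d$ into cubes of side $r$, and consider those in $\Sigma$. By Proposition \ref{prop:inputs}, the probability that a fraction $\delta$ of them contain no cluster of size $\theta_pr^d/2$ is at most $\exp(-c\delta|\Sigma|/r)$. This too is negligible, since $\delta a/r\to\infty$. Let $E^0$ be $\cD_\Lambda(V)$ with these three events removed. The probability bound holds because $K^{1-d}\le a^{-9/5}$. Here we use $d\ge3$.

On $E^0$, all but a fraction $o(1)$ of the cubes have the following three properties. They lie on one side of $\pa V$. They contain $\theta_pr^d/2$ vertices at which $S$ agrees with $V$. The density of $S$ in them is within $\theta_p/4$ of $0$ or $1$, by isoperimetry. In such a cube, the majority of $S$ agrees with $V$. The minorities have total volume at most $CrL^{d-1}$.
\end{proof}

\section{Discrete to continuous: flatness of the cut}\label{sec:flat}

We now show that $\pa S$ stays within bounded distance of a nearly straight curve in most cross-sections. Sets of vertices are identified with unions of unit cubes.

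\subsection{An energy bound}
Fix $\e>0$. Let $\varphi:\R^d\to[0,1]$ be smooth with $\int\varphi\ge1-\e$, and supported in the interior of a cube $\square'$ that is concentric with $\square=[-\frac12,\frac12]^d$ and strictly smaller.

\begin{lem}\label{lem:ld}
Fix $M,t>0$. Consider the event that some $S\subset R\square'$ has a closed relative edge boundary of size at most $MR^{d-1}$ and satisfies $\tau(\int_{S/R}\nabla\varphi)\ge t$. Its probability is at most $\exp(-(t-o_R(1))R^{d-1})$.
\end{lem}
\begin{proof}
The sets $F\subset\square'$ of relative perimeter at most $M$ with $\tau(\int_F\nabla\varphi)\ge t$ form a compact subset of $L^1$. It therefore suffices to bound the probability that $S/R$ is very close to one such $F$. By convexity,
\[
\int_{\pa^*F}\tau(\nu)\ge\tau\Big(\int_{\pa^*F}\varphi\,\nu\Big)\ge t,
\]
where $\pa^*F$ is the reduced boundary inside $\square'$ and $\nu$ is its normal.

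Let $\delta>0$. De Giorgi's structure theorem and Vitali's covering theorem give finitely many disjoint Euclidean balls in $\square'$, with radii $r_i$ and normals $\nu_i$, having two properties. In each ball, $F$ differs from the half-ball with normal $\nu_i$ by volume at most $\delta^3r_i^d$. The areas of the equatorial discs, weighted by $\tau(\nu_i)$, add up to at least $t-\delta$.

In each ball inscribe the cylinder with axis $\nu_i$, radius $(1-\delta)r_i$ and height $2\delta r_i$, and dilate it by $R$. If $S/R$ is close to $F$, then each half of the cylinder has a layer in which $S$ differs from the half-ball at no more than $C\delta^2(r_iR)^{d-1}$ vertices. Closing all edges at these vertices disconnects the two bases. Choosing the vertices and closing the edges costs a factor at most $\exp(C\delta(r_iR)^{d-1})$. Now use \eqref{eq:tau} and the independence of the balls, and let $\delta\to0$.
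\end{proof}

For $x\in\R^d$, let $\square_x$ and $\square'_x$ be the translates of $R\square$ and $R\square'$ centered at the lattice point nearest to $x$. Define
\[
g(x):=\frac{1}{R^d\int\varphi}\int_S\varphi\Big(\frac{x'-x}{R}\Big)dx',\qquad N:=-\nabla g,\qquad b(x):=\frac{c_1}{R^{d}}\,\#\{\text{blocks of }\Gamma\text{ meeting }\square'_x\}.
\]
The small constant $c_1$ is fixed below. Let $\Omega$ be the infinite vertical cylinder over $[\sqrt L,L-\sqrt L]^{d-1}$.

\begin{prop}\label{prop:energy}
If $R$ is large in terms of $\e$, then on at least half of $E^0$,
\begin{equation}\label{eq:energy}
\int_\Omega\big[\max(b,\tau(N))-w\cdot N\big]\le C\e L^{d-1}.
\end{equation}
\end{prop}
\begin{proof}
\step{I}{One cube} Consider the bad blocks whose status is determined inside $\square_x$, and link two of them if they are within $10C_d\ell$. Let $n_x$ be the number of these that lie in linked components of size at least $\log^2R$. A Peierls sum gives $\E e^{n_x}\le2$ for large $R$.

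Let $x\in\Omega$. Every component of $\Gamma_0$ meeting $\square'_x$ leaves $\square_x$. By Lemma \ref{lem:cut} and \eqref{eq:attach}, we can therefore fix $c_1$ so that $R^db(x)\le n_x$. Also $|\pa S\cap\square'_x|\le C_1n_x$.

Let $Y_x$ be the larger of $n_x$ and the supremum of $R^d(\int\varphi)\,\tau(N(x'))$. The supremum runs over all $x'$ with $\square_{x'}=\square_x$, and over all sets $S$ whose boundary in $\square'_x$ is closed and has size at most $C_1n_x$. Thus $Y_x$ depends only on the edges in $\square_x$. We claim that
\[
\prob(Y_x\ge t)\le3e^{-(1-\e)t}\quad\text{for all }t\ge0.
\]
By isoperimetry, the supremum is at most $C_\varphi\min(R^{-1}n_x^{d/(d-1)},R^{d-1})$. So $Y_x\ge t$ forces $n_x\ge t$, unless $t/R^{d-1}$ lies in a fixed compact subset of $(0,\infty)$. In that range, Lemma \ref{lem:ld} handles the event $\{Y_x\ge t>n_x\}$. The claim follows, and with it $\E e^{(1-2\e)Y_x}\le C/\e$.

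\step{II}{All cubes} Fix a partition into cubes of side $R$. By independence, Chebyshev's inequality and Lemma \ref{lem:count}(2), the sum of $Y_x$ over the cubes meeting $\Gamma$ is at most $(f(\xi)+C\e)L^{d-1}$, outside a negligible part of $E^0$. We may require this for all $R^d$ partitions at once. Averaging over them gives
\[
\int_\Omega\max(b,\tau(N))\le(f(\xi)+C\e)L^{d-1}.
\]
Since $g=1$ below the slab and $g=0$ above it, we have $\int_\Omega N=(\nu_\xi+o(1))L^{d-1}$. Now use \eqref{eq:flatpiece}.
\end{proof}

\subsection{Approximating the cut by curves}
A \emph{cell} is a vertical planar strip in $\Omega$, obtained by fixing integers $y_2,\dots,y_{d-1},k$ and requiring $\zeta\cdot y-ka\in[a/10,2a/5]$. The number of cells is of order $L^{d-1}/a$. In each cell, $\pa V_+$ follows a line of slope $u_1$ and $\pa V_-$ follows a line of slope $v_1$.

\begin{defn}
Let $V=V_+$, and let $\eta,R'>0$. A cell is \emph{flat} if it is crossed by a curve $z=h(y_1)$ such that:
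\begin{enumerate}
\item $h(y_1)-u_1y_1$ is $\eta$-Lipschitz, and the curve stays within $\eta a$ of $\pa V$;
\item at most $\eta a$ blocks of $\Gamma$ are within $100\ell$ of the cell but farther than $R'$ from the curve.
\end{enumerate}
The blocks in (2) are called \emph{stray}. For $V_-$, replace $u_1$ by $v_1$.
\end{defn}

\begin{prop}\label{prop:flat}
For every $\eta>0$ there are $R$ and $R'$ such that, for large $a$ and $L$, the following holds. For each sign there is an event $E_\pm$, contained in the event $E^0$ for $V_\pm$, with
\[
\prob(E_\pm)\ge\exp\big(-(f(\xi)+a^{-3/2})L^{d-1}\big),
\]
on which all but a fraction $\eta$ of the cells are flat.
\end{prop}
\begin{proof}
We treat $V_+$, on the event of Proposition \ref{prop:energy}. Call an integral \emph{small} if its ratio to $L^{d-1}$ can be made arbitrarily small by decreasing $\e$ and then taking $a$ and $L$ large.

\step{I}{The normals} By \eqref{eq:energy}, the integrals of $\tau(N)-w\cdot N$ and $(b-\tau(N))_+$ are small, and $\int_\Omega|N|\le CL^{d-1}$. By homogeneity and compactness, $\int_\Omega\dist(N,\cK)$ is small.

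Let $\chi_1$ be a smooth $1$-periodic cutoff in the variable $\zeta\cdot y/a$, equal to one on $[\frac1{20},\frac9{20}]$ and supported in $(0,\frac12)$ modulo one. Let $\chi_2$ be a cutoff in $\nu_\xi\cdot x/a$, equal to one on $[-1,1]$ and supported in $(-2,2)$. Integration by parts and Proposition \ref{prop:event} give
\begin{equation}\label{eq:mean}
\int_\Omega\chi_1\chi_2N=\Big(\int\chi_1\,dy\Big)\nu_{u^\circ}+o(L^{d-1}).
\end{equation}

Put $\psi(x)=\dist(x,\R_+\nu_{u^\circ})$. A continuous function on a compact convex set agrees at each extreme point with the infimum of its affine majorants. So for every $\delta>0$ there is a linear form $\lambda$ with $\lambda\ge\psi$ on $\cK$ and $\lambda(\nu_{u^\circ})\le\delta$. Then $\psi\le\lambda+C_\delta\dist(\cdot,\cK)$ everywhere, and \eqref{eq:mean} shows that $\int\chi_1\chi_2\psi(N)$ is small.

Next, $|N|\le C\,\up\cdot N+C\dist(N,\cK)$, and $\up\cdot N$ has integral one on each vertical line. So \eqref{eq:mean} also shows that $\int\chi_1(1-\chi_2)|N|$ is small. Hence, with
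\[
m:=\psi(N)+(b-\tau(N))_+,\qquad \mu(y):=\int m(y,z)\,dz,
\]
the integral $\int\chi_1\mu\,dy$ is small.

\step{II}{One column} The definition of $m$ gives
\[
|\pa_{y_1}g+u_1^\circ\pa_zg|\le Cm,\qquad \pa_zg\le Cm,\qquad b\le-C\pa_zg+Cm.
\]
Define $h_0(y)$ by $\int(g-\mathbf 1_{z\le h_0(y)})\,dz=0$. Then $|\pa_{y_1}h_0-u_1^\circ|\le C\mu$, and for every $z_0$,
\begin{equation}\label{eq:tails}
\int_{z>z_0}b\,dz\le Cg(y,z_0)+C\mu,\qquad\int_{z<z_0}b\,dz\le C(1-g(y,z_0))+C\mu.
\end{equation}
In particular $\int b\,dz\le C+C\mu$.

Suppose $\mu(y)\le c$, and pick $z_*$ with $g(y,z_*)=\frac12$. Then $g\le\frac34$ above $z_*$ and $g\ge\frac14$ below it. Isoperimetry gives $\min(g,1-g)\le CRb$, so $\int|g-\mathbf 1_{z\le z_*}|\,dz\le CR$. Thus $|h_0-z_*|\le CR$. Moreover, within $R'/8$ of $z_*$ there is a point above it where $g\le CR/R'$, and a point below it where $1-g\le CR/R'$. For $R'\gg R$, \eqref{eq:tails} yields
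\begin{equation}\label{eq:far}
\int_{|z-h_0(y)|>R'/4}b\,dz\le C(R/R'+\mu(y)).
\end{equation}

\step{III}{One cell} For the moment, allow real values of $y_2,\dots,y_{d-1}$, and widen each cell to the range $[a/20,9a/20]$. Given $\delta>0$, Step I shows that for small $\e$, all but a fraction $\delta$ of these cells satisfy $\int\mu\,dy_1\le\delta^2a$. By Proposition \ref{prop:event}, we may also assume that $|g-\mathbf 1_V|$ has integral $o(a^2)$ over the part of the cell where $|\nu_\xi\cdot x|\le2a$.

In such a cell, the maximal function of $\mu$ is at most $\delta$ outside a set of length $C\delta a$. Off that set, $h_0-u_1y_1$ is $C\delta$-Lipschitz. Extend it with the same constant to obtain a curve $h$. By Step II, this curve stays within $C\delta a$ of $\pa V$. By \eqref{eq:tails} and \eqref{eq:far}, the integral of $b$ over the points of the cell at vertical distance more than $R'/4$ from the curve is at most $C(\delta+R/R')a$.

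Finally, give each integer cell the curve of a real cell chosen uniformly within distance $cR$. Since $b$ is a density of $\Gamma$ at scale $R$, the average number of blocks near the cell and farther than $CR'$ from its curve is at most $C(\delta+R/R')a$. Apply Markov's inequality with $\delta$ and $R/R'$ small, and rename $R'$.
\end{proof}

\section{Crossing two interfaces}\label{sec:cross}

Let $\om$ have law $\prob(\cdot\mid E_+)$. Let $\om'$ be an independent sample of $\prob(\cdot\mid E_-)$ translated by $t\up$, where $t$ is a uniform integer in $[0.45a,0.55a]$. We write $S$ for the set belonging to $\om$, and $S'$ for the translated set belonging to $\om'$.

From now on, connections are taken inside $\Lambda^\xi_{L,3H}$. Let $P$ and $Q$ be the parts of this slab where $\nu_\xi\cdot x\ge2H$ and $\nu_\xi\cdot x\le-2H$, and let $Z:=\prob(P\nc Q)$. Both $S$ and $S'$ contain $Q$, avoid $P$ and have closed boundary in the slab. By \eqref{eq:tau} and Proposition \ref{prop:flat},
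\begin{equation}\label{eq:budget}
\prob(E_+)\,\prob(E_-)\ge Z^2\exp\big(-3a^{-3/2}L^{d-1}\big).
\end{equation}

\subsection{Certifying a crossing point}
In a cell we use the coordinates $\alpha=\nu_u\cdot x$ and $\beta=\nu_v\cdot x$, with sup-norm $\|\cdot\|$. The boundaries of $V_+$ and $V_-+t\up$ follow lines $\alpha=\text{const}$ and $\beta=\text{const}$, which meet at a point $x^\circ$ near the middle of the cell. Fix $a_0=ca$ so that the ball of radius $100a_0$ about $x^\circ$ lies well inside the cell, $\Sigma$ and $\Sigma+t\up$.

Suppose the cell is flat for both configurations. The two curves then meet at a single point $x$, within $C\eta a$ of $x^\circ$. Fix a large $\Delta\ge R'/\eta$. We attach three objects to the cell.

\medskip\noindent\emph{Pins.} Let $\Delta_j=2^j\Delta$ for $0\le j\le J$, where $\Delta_J\in[a_0,2a_0)$. Let $\mathbb G_j$ be the square grid of mesh $\Delta_j$ in the coordinates $(\alpha,\beta)$, with an independent uniform offset. The \emph{pin} at $q\in\mathbb G_j$ is the set of vertices within $20\ell$ of the square of side $\Delta_j^{1/3}$ centered at $q$.

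Let $X$ be the center of the square of $\mathbb G_0$ containing $x$. The \emph{pins of $X$} are those at $q\in\mathbb G_0$ with $\|q-X\|\le10\Delta$, and those at $q\in\mathbb G_j$, $j\ge1$, for which both coordinates of $q-X$ have modulus in $[\Delta_j,10\Delta_j]$. The \emph{type} of a pin is the pair of signs of these coordinates.

A pin is \emph{correct} for $\om$ in two cases: its first sign is $+$, it avoids $S$ and it is connected to $P$; or its first sign is $-$, it lies in $S$ and it is connected to $Q$. For $\om'$ we use the second sign and $S'$.

\medskip\noindent\emph{Seeds.} Choose $s^A$ uniformly in $x^\circ+[a_0,2a_0]\times[-2a_0,-a_0]$, and $s^B$ uniformly in the opposite square. The \emph{seeds} are the cubes of radius $C_0\Delta$ about these points, where $C_0$ is a large constant. They are \emph{well placed} if the $A$-seed lies in $S'\setminus S$ and the $B$-seed lies in $S\setminus S'$.

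\medskip\noindent\emph{Tubes.} The \emph{planar tube} from $X$ to $s^A$ consists of the points $x'$ of the cell within $\|\cdot\|$-distance $\frac1{100}\min(\|x'-X\|,\|x'-s^A\|)$ of the segment $[X,s^A]$. Let $T^A$ be the set of edges within $20\ell$ of it and outside $B(X,C_0\Delta/2)$. Define $T^B$ in the same way, and let $O:=B(X,C_0\Delta)$. Put $r(e):=\Delta+\dist(e,\{X,s^A,s^B\})$. The \emph{load} of $\om$ at $X$ is
\[
\sum_{e\in\pa S\cap(T^A\cup T^B)}\frac1{r(e)},
\]
and the load of $\om'$ is defined with $S'$.

\medskip
For cell $i$, set $X_i=X$ if the cell is flat for both configurations, all pins of $X$ are correct for both, and both loads are at most $\eta^{1/3}$. Otherwise set $X_i=*$.

\begin{lem}\label{lem:cert}
Let $\eta$ be small and $\Delta$ large. Averaged over the cells, the probability that $X_i=*$ is at most $C\sqrt\eta$, and the probability that the seeds are not well placed is $o(1)$.
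\end{lem}
\begin{proof}
The second claim follows from Proposition \ref{prop:event}, since the size of a seed does not depend on $a$. For the first, take a cell that is flat for both configurations. We argue for $\om$; the case of $\om'$ is symmetric.

\step{I}{Averaging over $t$} Let $d_\gamma$ be the distance from a stray block $\gamma$ to the curve, and set
\[
W:=\sum_{\gamma\text{ stray}}\frac{\mathbf 1\{|\gamma-x|\le C_2(\Delta+d_\gamma)\}}{\Delta+|\gamma-x|},
\]
with $C_2$ a large constant. As $t$ varies, $x$ moves monotonically along each curve at a speed of order one. Each summand therefore adds up to at most $C$ over all $t$. There are at most $\eta a$ stray blocks, so $\E W\le C\eta$.

Every block of $\Gamma$ meeting a tube is stray and is counted in $W$. Hence the load is at most $CW$ plus terms $C\sum_\gamma(\Delta+|\gamma-s|)^{-1}$ for $s\in\{s^A,s^B\}$. Averaging over the seeds, these terms have mean at most $C\eta$. So the load exceeds $\eta^{1/3}$ with probability at most $C\eta^{2/3}$.

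\step{II}{The side of a pin} Except with probability $C\sqrt\eta$, all lines of $\mathbb G_0$ are at distance at least $\sqrt\eta\,\Delta$ from $x$. Assume this. Consider the points $q\in\mathbb G_j$ with $\|q-x\|\le20\Delta_j$, where for $j\ge1$ we also require $|\alpha(q)-\alpha(x)|\ge\Delta_j/2$. Join each by a segment to such a point of $\mathbb G_{j+1}$ on the same side of the curve. For $j=J$, draw instead a vertical segment away from the curve, ending where $|\nu_\xi\cdot x'|=5H/2$.

These segments and the pins stay farther than $R'+100\ell$ from the curve. A given stray block lies within $50\ell$ of a pin or segment of level $j$ with probability at most $C/\Delta_j$, by the randomness of the offsets. Apart from the vertical segments, this can happen only if $|\gamma-x|\le C\Delta_j$ and $\Delta+d_\gamma\ge c\Delta_j$. Summing over $j$ and $\gamma$, all pins and segments keep away from $\Gamma$ except with probability $CW+C\eta$. In that case each pin lies on the required side of $\pa S$. In particular, $\pa S$ passes within $C\Delta$ of $x$.

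\step{III}{The connection of a pin} Follow the segments from a pin of level $j$ to $P$ or $Q$. Let $\mathcal A$ consist of the blocks along this path, together with all bad components that meet or neighbor them. None of these components is attached. By \eqref{eq:attach}, one that is met at distance $s$ from $x$ has diameter at most $\ell\log^2(R+C\Delta+Cs)$.

Near the pin this bound is much less than $\Delta_j^{1/3}$, and only boundedly many segments pass there. So the square of the pin contains a point from which one reaches infinity avoiding $\mathcal A$, by leaving the plane of the cell perpendicularly. Hence the exterior boundary of $\mathcal A$ has a block meeting that square. It also has a block at the far end of the path. This boundary consists of good blocks, and it is connected by Proposition \ref{prop:timar}. The pin is therefore connected to $P$ or $Q$, as required.
\end{proof}

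Keep only the cells whose coordinates $y_2,\dots,y_{d-1}$ lie in one residue class modulo an integer of order $\Delta$. We choose this integer so that the tubes, seeds and cubes $O$ of different cells are far apart. Let $n$ be the number of cells kept.

By Markov's inequality, we may fix the class, $t$, the grids and the seeds so that both conclusions of Lemma \ref{lem:cert} persist. Only $\om$ and $\om'$ remain random. Since $n\ge c\Delta^{2-d}L^{d-1}/a$, \eqref{eq:budget} becomes
\begin{equation}\label{eq:budget2}
\prob(E_+)\,\prob(E_-)\ge Z^2e^{-o(n)}.
\end{equation}

\subsection{The crossing points are nearly deterministic}
Lemma \ref{lem:bhk} trades two crossing interfaces for their lower and upper envelopes. Each envelope has a kink at the crossing, and so determines the crossing by itself. The location is thus paid for twice, which \eqref{eq:budget2} allows only if it has almost no entropy.

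Write $\Ent$ for Shannon entropy, and $\mathsf h$ for the binary entropy function.

\begin{lem}\label{lem:entropy}
For every set $I$ of cells, $X_I=(X_i)_{i\in I}$ satisfies
\[
\Ent(X_I)\le2\sum_{i\in I}\mathsf h\big(\Pr(X_i=*)\big)+o(n).
\]
\end{lem}
\begin{proof}
\step{I}{Uncrossing} Fix a possible value $\mathbf x$ of $X_I$, and consider the pins of its entries other than $*$. Let $P^*$ be the union of $P$ and the pins of type $(+,+)$. Let $Q^*$ be the union of $Q$ and the pins of type $(-,-)$. Put $\cD^*=\{P^*\nc Q^*\}$.

Let $F_1$ be the event that every pin of type $(+,-)$ is connected to $P$, and $G_2$ the event that every such pin is connected to $Q$. Define $F_2$ and $G_1$ in the same way for the type $(-,+)$. The $F$'s are $P^*$-like and the $G$'s are $Q^*$-like.

If $X_I=\mathbf x$, then $\om\in\cD^*\cap F_1\cap G_1$ and $\om'\in\cD^*\cap F_2\cap G_2$. Lemma \ref{lem:bhk} and \eqref{eq:budget2} give
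\begin{equation}\label{eq:twice}
\Pr(X_I=\mathbf x)\le e^{o(n)}q_1(\mathbf x)\,q_2(\mathbf x),
\end{equation}
where $q_1(\mathbf x)=\prob(\cD^*\cap F_1\cap F_2)/Z$ and $q_2(\mathbf x)=\prob(\cD^*\cap G_1\cap G_2)/Z$.

\step{II}{Disjointness} Let $X\ne X'$ be possible values in one cell, and let $s=\|X-X'\|\le a_0$. By symmetry, suppose $\alpha(X')-\alpha(X)=s$. Take $j=0$ if $s<6\Delta$, and otherwise choose $j\ge1$ with $3\Delta_j\le s<6\Delta_j$.

Then $X$ and $X'$ share a pin of level $j$ whose first coordinate lies between theirs and whose second coordinate lies below both. Its type is $(+,-)$ for $X$ and $(-,-)$ for $X'$. In the event defining $q_1$, it must be connected to $P$ for $X$ and cannot be for $X'$. A shared pin whose second coordinate lies above both plays the same role for $q_2$.

Thus, once the set of entries equal to $*$ is fixed, the events defining $q_1$ are disjoint subsets of $\{P\nc Q\}$. The same holds for $q_2$. So each of $q_1,q_2$ sums to at most one over such $\mathbf x$.

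\step{III}{Entropy} Let $I_*=\{i\in I:X_i=*\}$. By Step II and Gibbs' inequality, $-\E\log q_k(X_I)\ge\Ent(X_I\mid I_*)$ for $k=1,2$. Taking logarithms and expectations in \eqref{eq:twice} gives
\[
\Ent(X_I)\ge2\Ent(X_I)-2\Ent(I_*)-o(n).
\]
The lemma follows from the subadditivity of $\Ent(I_*)$.
\end{proof}

Below, $\kappa$ denotes a quantity that depends only on $\eta$ and tends to zero with $\eta$.

\begin{prop}\label{prop:local}
Let $\e_0\in(0,1)$. For large $a$ and $L$ there are a set $\mathcal I$ of cells, deterministic points $(x_i)_{i\in\mathcal I}$, and events $G,G'$ for one configuration each, with
\begin{equation}\label{eq:lower}
\prob(G)\,\prob(G')\ge Z^2e^{-\e_0n}.
\end{equation}
On $G$, the set $S$ is defined, contains the $B$-seeds of $\mathcal I$ and avoids its $A$-seeds. Moreover, the load of $\om$ at $x_i$ is at most $\eta^{1/3}$ for at least $(1-\kappa)n$ cells of $\mathcal I$. On $G'$, the same holds for $\om'$ and $S'$, with $A$ and $B$ exchanged.
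\end{prop}
\begin{proof}
Let $I$ be a uniform set of $k=\lfloor\e_0n/100\rfloor$ cells. By Lemmas \ref{lem:cert} and \ref{lem:entropy} and the concavity of $\mathsf h$, the mean of $\Ent(X_I)$ is at most $\kappa k$. When cells are added in random order, the mean increments of entropy decrease. So the mean of $\Ent(X_i\mid X_I)$ over $I$ and $i$ is also at most $\kappa$. Fix $I$ satisfying both bounds, with a larger $\kappa$.

Predict each $X_i$ by its most likely value given $X_I$. The error probability is at most $\Ent(X_i\mid X_I)$. Let $I_0$ be the set of cells whose seeds are not well placed, so that $\E|I_0|$ and $\Ent(I_0)$ are $o(n)$. With probability at least $\frac12$, at least $(1-\kappa)n$ cells outside $I_0$ have a correct prediction different from $*$.

The pair $(X_I,I_0)$ has entropy at most $2k$. By Markov's inequality, with probability at least $\frac9{10}$ it lies in a set of at most $e^{20k}$ values. Some value therefore occurs together with the preceding event with probability at least $\frac25e^{-20k}$.

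Fix this value. Let $\mathcal I$ be the set of cells outside $I_0$ whose prediction is not $*$, and let $x_i$ be the predictions. Let $G$ be the part of $E_+$, and $G'$ the part of the translate of $E_-$, on which the stated properties hold. Independence and \eqref{eq:budget2} give \eqref{eq:lower}.
\end{proof}

\subsection{Bridging the crossings}\label{sec:bridge}
We now grow the seeds until they nearly meet, so that the strict form of Lemma \ref{lem:strict} applies. A seed may grow only along edges that are open in both configurations. For independent configurations these edges need not percolate, so we couple the two. We can afford to give up independence because the crossing points are now deterministic.

\begin{prop}\label{prop:gain}
If $\eta$ is small and $\Delta$ is large, there is $c_\Delta>0$, independent of $\e_0$, $a$ and $L$, such that
\[
\prob(G)\,\prob(G')\le Z^2e^{-c_\Delta n}.
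\]
\end{prop}
\begin{proof}
For $i\in\mathcal I$, let $T_i^A,T_i^B,O_i$ be the tubes and the cube defined from $x_i$. Write $\KL$ for relative entropy, identifying a Bernoulli law with its parameter.

\step{I}{The exploration} Give the edges independent uniform variables $\lambda_e\in[0,1]$. Let $A_0$ and $B_0$ start as the unions of the $A$-seeds and of the $B$-seeds of $\mathcal I$. As long as possible, pick an unrevealed edge $e$ of some $T_i^A$ with an endpoint in $A_0\setminus O_i$, or of some $T_i^B$ with an endpoint in $B_0\setminus O_i$.

Let $\pi_e$ be the probability under $\prob(\cdot\mid G)$ that $e$ is open, given the values of $\om$ revealed so far. Define $\pi'_e$ from $G'$ and $\om'$ in the same way. Reveal
\[
\om_e=\mathbf 1\{\lambda_e<\pi_e\},\qquad\om'_e=\mathbf 1\{\lambda_e<\pi'_e\}.
\]
If both equal one, add the other endpoint of $e$ to $A_0$ or $B_0$ accordingly. At the end, complete each configuration from its own conditional law.

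The marginal laws are $\prob(\cdot\mid G)$ and $\prob(\cdot\mid G')$. Seen from either configuration, the exploration is a randomized algorithm that queries edges one at a time. Let $M$ be the number of cells for which $O_i$ ends up meeting both $A_0$ and $B_0$. No edge inside $O_i$ is ever revealed.

\step{II}{The gain} At any stage, let $A_1$ consist of the $A$-seeds and the endpoints of the revealed $\om$-open edges of the $A$-tubes. Define $A_2$ with $\om'$, and define $B_1,B_2$ from the $B$-seeds and $B$-tubes. Then $A_0\subset A_1\cap A_2$ and $B_0\subset B_1\cap B_2$. Let $\widetilde Z$ denote disconnection probabilities in the graph of unrevealed edges.

The chain rule for relative entropy gives, at the final stage,
\begin{align*}
-\log\prob(G)&\ge\E\sum_e\KL(\pi_e\|p)-\E\log\widetilde Z(P\cup A_1,Q\cup B_1),\\
-\log\prob(G')&\ge\E\sum_e\KL(\pi'_e\|p)-\E\log\widetilde Z(P\cup B_2,Q\cup A_2),
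\end{align*}
where the sums run over the revealed edges.

Now follow $\widetilde Z(P\cup A_1\cup B_2,Q)$ through the exploration. Each new edge has an endpoint in $A_1\cup B_2$. So the current value is $pz_1+(1-p)z_0$, where $z_1$ and $z_0$ are its two possible next values. The next value is selected by $\om_e$ in an $A$-tube and by $\om'_e$ in a $B$-tube. For every $\pi\in[0,1]$,
\[
-\log\big(pz_1+(1-p)z_0\big)\le\KL(\pi\|p)-\pi\log z_1-(1-\pi)\log z_0.
\]
The same applies to $\widetilde Z(P,Q\cup A_2\cup B_1)$, which uses the other bit at each step. Both quantities start at values at most $Z$. Summing over the steps,
\begin{multline*}
-2\log Z\le\E\sum_e\big[\KL(\pi_e\|p)+\KL(\pi'_e\|p)\big]\\
-\E\log\widetilde Z(P\cup A_1\cup B_2,Q)-\E\log\widetilde Z(P,Q\cup A_2\cup B_1).
\end{multline*}
Each cell counted by $M$ supplies an unrevealed path of length at most $C\Delta$ in $O_i$ from $A_0$ to $B_0$. Subtracting the displays and applying Lemma \ref{lem:strict}, we find
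\begin{equation}\label{eq:gain}
\prob(G)\,\prob(G')\le Z^2\exp\big(-e^{-C\Delta}\,\E M\big).
\end{equation}
It remains to show that $\E M\ge n/2$.

\step{III}{Few edges are weak} Call a revealed edge \emph{weak} for $\om$ if $\pi_e<p'$. Let $\cG=\cG(\om)$ be the set of cells of $\mathcal I$ with load at most $\eta^{1/3}$. Let $\widehat\pi_e$ be the probability that $\om_e=1$ given both the past and $\cG$. The information that the exploration gains about $\cG$ is at most its entropy, so
\begin{equation}\label{eq:kl1}
\E\sum_e\KL(\widehat\pi_e\|\pi_e)\le n\log2.
\end{equation}

Fix a value $\mathsf g$ of $\cG$, and put $\mathbb Q=\prob(\cdot\mid G,\cG=\mathsf g)$. Let $T_j(\mathsf g)$ be the set of edges in the tubes of $\mathsf g$ with $2^j\le r(e)<2^{j+1}$. Write ``out'' for the configuration off $T_j(\mathsf g)$. Closing $\pa S\cap T_j(\mathsf g)$ completes a cut, so $\mathbb Q$-almost surely
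\[
\prob(P\nc Q\mid\text{out})\ge(1-p)^{|\pa S\cap T_j(\mathsf g)|}.
\]
Jensen's inequality then gives
\[
\log Z\ge-\KL(\mathbb Q^{\text{out}}\|\prob^{\text{out}})-C\,\E_{\mathbb Q}|\pa S\cap T_j(\mathsf g)|.
\]
Since $\KL(\mathbb Q\|\prob)=-\log\prob(G,\cG=\mathsf g)$, the chain rule yields
\[
\E_{\mathbb Q}\KL\big(\mathbb Q(\cdot\mid\text{out})\,\|\,\prob(\cdot\mid\text{out})\big)\le\log\frac{Z}{\prob(G,\cG=\mathsf g)}+C\,\E_{\mathbb Q}|\pa S\cap T_j(\mathsf g)|.
\]
By the chain rule along the exploration and the convexity of $\KL$, the left side is at least the expected sum of $\KL(\widehat\pi_e\|p)$ over the revealed edges of $T_j(\mathsf g)$. By \eqref{eq:lower} and $\prob(G')\le Z$, we have $\prob(G)\ge Ze^{-n}$. Averaging over $\mathsf g$,
\begin{equation}\label{eq:kl2}
\E\sum_{e\in T_j(\cG)}\KL(\widehat\pi_e\|p)\le Cn+C\,\E|\pa S\cap T_j(\cG)|.
\end{equation}

By Pinsker's inequality, a weak edge has $\KL(\widehat\pi_e\|\pi_e)+\KL(\widehat\pi_e\|p)\ge c$. Add \eqref{eq:kl1} and \eqref{eq:kl2}, multiply by $2^{-j}$, and sum over $2^j\ge\Delta/2$. This gives
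\[
\E\sum_{i\in\cG}\ \sum_{\substack{e\in T_i^A\cup T_i^B\\ e\text{ weak for }\om}}\frac1{r(e)}\le C\big(\Delta^{-1}+\eta^{1/3}\big)n.
\]
The same bound holds for $\om'$.

\step{IV}{The seeds reach the crossing} Place a lattice of sites in each planar tube, with mesh between $c\ell$ and $\ell$. A site is \emph{blocked} if it is bad for the Bernoulli configuration $\mathbf 1\{\lambda_e<p'\}$, or if it is within $10\ell$ of an edge that is weak for $\om$ or $\om'$.

A revealed edge with $\lambda_e<p'$ that is not weak is open in both configurations. So a path of unblocked sites from the inner half of a seed to $B(x_i,\frac34C_0\Delta)$ carries the exploration into $O_i$. If there is no such path, planar duality gives a $*$-path of blocked sites across the tube. For some $s\ge\Delta$, this path contains $cs$ consecutive sites near which $r(e)$ is of order $s$.

By a Peierls bound, with probability tending to one as $\Delta\to\infty$, no such string in the cell has more than half of its sites bad. The other sites of the string are then near weak edges, which forces $\sum_{e\text{ weak}}1/r(e)\ge c$ in that cell. By Step III and Proposition \ref{prop:local}, the expected fraction of cells not counted by $M$ is at most
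\[
2\kappa+C(\Delta^{-1}+\eta^{1/3})+o_\Delta(1).
\]
This is below $\frac12$ for small $\eta$ and large $\Delta$. Now \eqref{eq:gain} completes the proof.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Suppose the theorem fails, and carry out the construction of Section \ref{sec:energy}. Fix $\eta$ small enough for Lemma \ref{lem:cert} and Proposition \ref{prop:gain}. Take $R$ and $R'$ from Proposition \ref{prop:flat}, then fix $\Delta$ large, and choose $\e_0<\min(c_\Delta,1)$. For large $a$ and $L$, Propositions \ref{prop:local} and \ref{prop:gain} give
\[
Z^2e^{-\e_0n}\le\prob(G)\,\prob(G')\le Z^2e^{-c_\Delta n},
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
The norm $\tau_p$ is the support function of $W_p$. Suppose $w\in\pa W_p$ has two distinct outer unit normals $\nu,\nu'$. They are independent, because $W_p$ has non-empty interior. But
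\[
\tau_p(\nu+\nu')\ge w\cdot(\nu+\nu')=\tau_p(\nu)+\tau_p(\nu'),
\]
contrary to Theorem \ref{thm:main}. A convex body with a unique supporting hyperplane at each boundary point has a $C^1$ boundary.
\end{proof}

\appendix
\section{Percolation inputs}

The second limit in \eqref{eq:tau} exists, does not depend on the shape or position of the base, and extends to a norm for $p\in(p_c,1)$; see \cite{C00,C06}. We also use the following three results. The first is Theorem 1.5 of \cite{BHK}, in its form for sets of vertices.

\begin{thm}\label{thm:bhk}
Consider independent bond percolation on a finite graph, with arbitrary edge parameters, and let $P,Q$ be disjoint sets of vertices. Conditionally on $P\nc Q$, any two functions of $(C_P,C_Q)$ that are increasing in $C_P$ and decreasing in $C_Q$ are non-negatively correlated.
\end{thm}

The second follows from the coarse graining of Pisztora \cite{Pi} and the slab theorem of Grimmett and Marstrand \cite{GM}.

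\begin{prop}\label{prop:inputs}
Let $d\ge3$ and $p>p_c(d)$.
\begin{enumerate}
\item The probability that a vertex is good tends to one as $\ell\to\infty$.
\item For large $r$, the configuration in a cube of side $r$ has a cluster of at least $\theta_pr^d/2$ vertices with probability at least $1-e^{-cr^{d-1}}$.
\end{enumerate}
\end{prop}

The third is proved in \cite{Ti}.

\begin{prop}\label{prop:timar}
Let $\mathcal A\subset\Z^d$ be finite and $*$-connected. The set of $*$-neighbors of $\mathcal A$ that are joined to infinity outside $\mathcal A$ is connected.
\end{prop}

\begin{thebibliography}{99}
\bibitem{ACC} K. Alexander, J. T. Chayes and L. Chayes. The Wulff construction and asymptotics of the finite cluster distribution for two-dimensional Bernoulli percolation. \emph{Comm. Math. Phys.} 131 (1990).
\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn. Some conditional correlation inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29 (2006).
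\bibitem{BLPR} M. Biskup, O. Louidor, E. B. Procaccia and R. Rosenthal. Isoperimetry in two-dimensional percolation. \emph{Comm. Pure Appl. Math.} 68 (2015).
\bibitem{CI} M. Campanino and D. Ioffe. Ornstein--Zernike theory for the Bernoulli bond percolation on $\Z^d$. \emph{Ann. Probab.} 30 (2002).
\bibitem{C00} R. Cerf. Large deviations for three dimensional supercritical percolation. \emph{Ast\'erisque} 267 (2000).
\bibitem{C06} R. Cerf. \emph{The Wulff Crystal in Ising and Percolation Models}. Lecture Notes in Math. 1878, Springer, 2006.
\bibitem{CK} R. Cerf and R. Kenyon. The low-temperature expansion of the Wulff crystal in the 3D Ising model. \emph{Comm. Math. Phys.} 222 (2001).
\bibitem{G2} J. Gold. Intrinsic isoperimetry of the giant component of supercritical bond percolation in dimension two. arXiv:1611.00351.
\bibitem{G3} J. Gold. Isoperimetry in supercritical bond percolation in dimensions three and higher. arXiv:1602.05598.
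\bibitem{GRST} N. Gozlan, C. Roberto, P.-M. Samson and P. Tetali. Transport proofs of some discrete variants of the Pr\'ekopa--Leindler inequality. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 22 (2021).
\bibitem{GM} G. R. Grimmett and J. M. Marstrand. The supercritical phase of percolation is well behaved. \emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
\bibitem{LT} P. Lammers and M. Tassy. Macroscopic behavior of Lipschitz random surfaces. arXiv:2004.15025.
\bibitem{Lo} L. Lov\'asz. Submodular functions and convexity. In \emph{Mathematical Programming: The State of the Art}, Springer, 1983.
\bibitem{Mo} A. Montanari. Estimating random variables from random sparse observations. \emph{European Trans. Telecommun.} 19 (2008).
\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, 2026.
\bibitem{Pf} C.-E. Pfister. Interface free energy or surface tension: definition and basic properties. arXiv:0911.5232.
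\bibitem{Pi} \'A. Pisztora. Surface order large deviations for Ising, Potts and percolation models. \emph{Probab. Theory Related Fields} 104 (1996).
\bibitem{Sh} S. Sheffield. Random surfaces. \emph{Ast\'erisque} 304 (2005).
\bibitem{Ti} \'A. Tim\'ar. Boundary-connectivity via graph theory. \emph{Proc. Amer. Math. Soc.} 141 (2013).
\bibitem{Zh} Y. Zhang. Limit theorems for maximum flows on a lattice. \emph{Probab. Theory Related Fields} 171 (2018).
\end{thebibliography}

\end{document}
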